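\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{main}{Main Theorem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{corollary}{Corollary}[section]
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]
\newtheorem{question}{Question}[section]
\newtheorem{exam}{Example}[section]
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\vol}{\operatorname{vol}}

\begin{document}
\title{Lattice Point Estimates over Global Sublevel Sets}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Beginning with Mahler, the number $N_F(m)$ of integer solutions of $|F(x)|\le m$ has been compared with the volume $V(F)m^{n/d}$ of the set of real solutions. For a decomposable form of finite type, of degree $d$ in $n$ variables, Thunder showed that the two are asymptotically equal. He obtained an error term independent of $F$ when $n$ and $d$ are coprime. We prove that
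$N_F(m)=V(F)m^{n/d}+O_{n,d}(m^{(n-1)/d})$
for all $n$ and $d$, and that this error term is best possible. Assuming only that $V(F)$ is finite, we prove a uniform asymptotic formula outside a bounded number of subspaces. To do so, we attach Newton polyhedra to $F$ and to its restrictions to rational subspaces, and sum dyadic pieces under a balancing condition.
\end{abstract}
\maketitle

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}
Inequalities $|F(x)|\le m$ in integer unknowns occur throughout number theory. We study them for \emph{decomposable forms}, that is, nonzero forms $F\in\Z[x_1,\dots,x_n]$ of degree $d\ge1$ which are products of $d$ linear forms over $\C$. All binary forms and all norm forms belong to this class. Put
\[
N_F(m)=\#\{x\in\Z^n:|F(x)|\le m\},\qquad V(F)=\vol\{x\in\R^n:|F(x)|\le1\}.
\]
The real solutions of $|F(x)|\le m$ form a set of volume $V(F)m^{n/d}$. This set is usually unbounded, with cusps along the zeros of $F$.

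\subsection{Main Questions}
We begin with two computations. For $F_p=x_1^3-2p^3x_2^3$ we have $V(F_p)=V(F_1)/p$, while the axis $x_2=0$ carries $2\lfloor m^{1/3}\rfloor+1$ solutions for every $p\ge1$. Next, the quartic form
\begin{equation}\label{G}
G(x)=\prod_{\pm,\pm}\big(x_1\pm\sqrt2\,x_2\pm\sqrt3\,x_3\big)
\end{equation}
has $V(G)<\infty$, but $N_G(1)=\infty$ because $G(x_1,x_2,0)=(x_1^2-2x_2^2)^2$. In both cases a rational subspace separates the count from the volume. This suggests two questions.

\begin{question}\label{q1}
Among the forms with $N_F(m)<\infty$ for all $m$, is $N_F(m)-V(F)m^{n/d}$ of order $o(m^{n/d})$ uniformly in the coefficients of $F$? What is its exact order?
\end{question}

\begin{question}\label{q2}
Suppose only that $V(F)<\infty$. Does the volume give the asymptotic number of solutions after a bounded number of subspaces have been removed?
\end{question}

\subsection{Earlier Estimates}
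In 1933, Mahler \cite{Ma} proved for irreducible binary forms of degree $d\ge3$ that
\[
N_F(m)=V(F)m^{2/d}+O_F\big(m^{1/(d-1)}\big).
\]
Ramachandra \cite{Ra} found an analogue for special norm forms of large degree. Schmidt \cite{S1} characterized the norm forms for which the number of solutions is always finite. Bounds independent of the coefficients were then given by Schmidt \cite{S4} and Evertse \cite{E1,E2}.

In 2001, Thunder \cite{T1} proved that $N_F(m)$ is finite for all $m$ exactly when $F$ is of \emph{finite type} (Definition \ref{ft}). In that case he showed $N_F(m)=O_{n,d}(m^{n/d})$, as Schmidt had conjectured, and
\begin{equation}\label{thunder}
N_F(m)=V(F)m^{n/d}+O_F\big(m^{(n-1)/(d-a(F))}(\log 2m)^{n-2}\big).
\end{equation}
Here $a(F)\ge1$ measures the linear dependence among the factors of $F$. In 2005, he obtained a power-saving error term independent of $F$ under the assumption $\gcd(n,d)=1$ \cite{T2}. Liu \cite{Li} extended these results to the $p$-adic setting. A survey is given in \cite{EGS}. We know of no earlier error term independent of $F$ for general $(n,d)$.

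\subsection{Model Result}
Our answers are as follows. The implied constants and $\delta>0$ depend only on $n$ and $d$.
\begin{itemize}
\item[{\bf A 1.1.}] For every form of finite type, $N_F(m)=V(F)m^{n/d}+O(m^{(n-1)/d})$. For each $m\ge1$, some form of finite type has an error of this order.
\item[{\bf A 1.2.}] For every form with $V(F)<\infty$, the number of solutions outside $O(1)$ proper subspaces is $V(F)m^{n/d}+O(m^{(n-\delta)/d})$. If $V(F)=\infty$, then the number of solutions outside any finite union of proper subspaces grows faster than $m^{n/d}$.
\end{itemize}
Compared with (\ref{thunder}), A 1.1 lowers the exponent and removes both the logarithm and the dependence on $F$. For $n=2$, it replaces Mahler's $O_F(m^{1/(d-1)})$ by $O_d(m^{1/d})$. A 1.2 covers forms such as (\ref{G}), which are not of finite type.

\subsection{Newton Polyhedra and the Subspace Theorem}
Our starting point is the method of Kim \cite{K} for measuring sublevel sets in unbounded domains. He cuts the domain into dyadic boxes and sorts their indices by the dual faces of a Newton polyhedron. One monomial dominates on each dual face. A condition on the position of the polyhedron, which he calls \emph{balanced}, makes the resulting sums converge geometrically.

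We apply this idea to the discrepancy between the count and the volume. We decompose dyadically in the sizes of the linear factors, and count each piece in a basis of $\Z^n$ adapted to that piece. The error of a piece is then controlled by the shortest lattice vector in an associated norm. The main point is that these errors have a sum bounded independently of $F$ (Proposition \ref{centers}). Each rational subspace has its own balanced polyhedron, which gives geometric decay away from one center in the index space. The Subspace Theorem shows that boundedly many centers suffice.

Several ingredients come from earlier work. Covering the solutions by convex bodies, and descending to subspaces by the quantitative Subspace Theorem, is Thunder's strategy in \cite{T1}. Our parameter $M$ is similar to the invariant height of \cite{T2}. Finiteness of $V(F)$ was characterized in \cite{BT,T1}, and the polytope in Section \ref{sec23} is the one used by Barthe \cite{Ba} for Brascamp--Lieb inequalities. Counting in a reduced basis is a standard use of Davenport's principle \cite{D,BW}. Theorem \ref{exc} is a uniform variant of Schmidt's Strong Subspace Theorem \cite{S2}; see \cite{FW,EF} for related parametric results. We derive it from \cite{S3}.

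\medskip\noindent
{\bf Notation.} Let $[d]=\{1,\dots,d\}$ and ${\bf 1}=(1,\dots,1)$. The maximum norm of a vector $x$ is $|x|$. For a vector $j$ and an index set $I$, put $j(I)=\sum_{i\in I}j_i$. A \emph{rational subspace} is a real subspace spanned by integer vectors. The absolute logarithmic Weil height is $h(\cdot)$. We write $A\lesssim B$ or $A=O(B)$ when $|A|\le CB$, and $A\approx B$ when $A\lesssim B\lesssim A$. Unless stated otherwise, these constants and the positive constants $c,C$ depend only on $n$ and $d$. Constants without a subscript may change between occurrences. Throughout, $m\ge1$ and $H=m^{1/d}$.

\medskip\noindent
{\bf Organization.} Section \ref{sec2} introduces the dyadic pieces and the polyhedra, and Section \ref{sec3} states the main theorems. Section \ref{sec4} relates the balancing condition to the volume. Section \ref{sec5} makes it uniform in the coefficients and states Theorem \ref{exc}. We estimate one piece in Section \ref{sec6}, prepare the summation in Section \ref{sec7}, and prove the main theorems in Section \ref{sec8}. The last section proves Theorem \ref{exc}.

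\section{Global Sublevel Sets and Newton Polyhedra}\label{sec2}

\subsection{Weighted Norms}
By factoring $F$ over $\R$ first, we can write
\[
F=\pm L_1\cdots L_d,\qquad L_{\bar\imath}=\overline{L_i},
\]
where $i\mapsto\bar\imath$ is an involution of $[d]$. Any such factorization will do. Define
\[
W=\{j\in\R^d:\ j_{\bar\imath}=j_i\ \text{for all }i,\ j([d])=0\},\qquad
\|x\|_j^2=\sum_{i=1}^d4^{j_i}|L_i(x)|^2 .
\]
The inequality of the arithmetic and geometric means gives
\begin{equation}\label{amgm}
|F(x)|^{1/d}\le\|x\|_j\qquad(j\in W).
\end{equation}

If the $L_i$ have rank less than $n$, then they have a common real zero $x\ne0$, since the system is closed under conjugation. The set $\{|F|\le1\}$ is then invariant under translation by $\R x$, so $V(F)=\infty$. Suppose that the rank is $n$. Then $\|\cdot\|_j$ is a Euclidean norm on $\R^n$. We denote the successive minima and the covolume of $\Z^n$ in this norm by
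\[
\lambda_1(j)\le\dots\le\lambda_n(j)\qquad\text{and}\qquad\Delta(j).
\]
For $I\subset[d]$ with $k$ elements, let $L_I=\bigwedge_{i\in I}L_i$. The Hermitian matrix of $\sum4^{j_i}|L_i|^2$ is real when $j\in W$. By the Cauchy--Binet formula, the norm induced on $\bigwedge^k\R^n$ is therefore
\begin{equation}\label{CB}
\|w\|_j^2=\sum_{\#I=k}4^{j(I)}|L_I(w)|^2.
\quad\text{In particular,}\quad
\Delta(j)^2=\sum_{\#I=n}4^{j(I)}|\det L_I|^2 .
\end{equation}

\subsection{Dyadic Pieces}
Let $\Gamma=\{j\in W:j_i-j_1\in\Z\text{ for all }i\}$. For $j\in\Gamma$, put
\[
D_j=\big\{x\in\R^n:\ |F(x)|\le m,\ \ 2^{j_i}|L_i(x)|\le2^{j_1}|L_1(x)|<2^{j_i+1}|L_i(x)|\ \text{ for all }i\big\}.
\]
A point with $0<|F(x)|\le m$ lies in exactly one $D_j$, namely the one with $j_i-j_1=\lfloor\log_2|L_1(x)/L_i(x)|\rfloor$. Thus
\begin{equation}\label{part}
\{x\in\R^n:0<|F(x)|\le m\}=\bigsqcup_{j\in\Gamma}D_j .
\end{equation}
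On $D_j$, the numbers $2^{j_i}|L_i(x)|$ are within a factor $2$ of each other, and their product is $|F(x)|$. Hence
\begin{equation}\label{ell}
D_j\subset\{x\ne0:\|x\|_j\le2\sqrt d\,H\}\qquad\text{and}\qquad\vol(D_j)\lesssim H^n/\Delta(j).
\end{equation}
Distinct points of $\Gamma$ are at distance at least $1/2$. So for each $\rho>0$,
\begin{equation}\label{geom}
\sup_{j'\in W}\sum_{j\in\Gamma}2^{-\rho|j-j'|}\le C(d,\rho).
\end{equation}

\subsection{Newton Polyhedra}\label{sec23}
For a polynomial $P$, let $\Lambda(P)$ be its set of exponents, and let ${\bf N}(P)$ be the convex hull of $\Lambda(P)$. This is the Newton polyhedron that \cite{K} assigns to the whole space. We use it for $F$ and for
\[
P_F(y)=\sum_{\#I=n}|\det L_I|^2\prod_{i\in I}y_i,\qquad\text{which satisfies}\quad \Delta(j)^2=P_F(4^{j_1},\dots,4^{j_d}).
\]

\begin{definition}[Balancing Condition]
Let $P$ be a homogeneous polynomial and let $U$ be a subspace of ${\bf 1}^\perp$. We call ${\bf N}(P)$ {\bf balanced along} $U$ if $P\ne0$ and
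$\max_{\alpha\in\Lambda(P)}\langle\alpha,u\rangle>0$ for every nonzero $u\in U$.
\end{definition}
For $U={\bf 1}^\perp$, this is the condition of \cite{K} that $\Lambda(P)$ and $-{\bf 1}$ generate the whole space as a cone.

\section{Statements of Main Theorems}\label{sec3}

\subsection{Forms of Finite Type}
Let $S\ne\{0\}$ be a rational subspace. In a basis of $S\cap\Z^n$, the restriction $F|_S$ is either zero or a decomposable form of degree $d$ in $\dim S$ variables.

\begin{definition}[Thunder \cite{T1}]\label{ft}
The form $F$ is of {\bf finite type} if $V(F|_S)<\infty$ for every nonzero rational subspace $S$, including $S=\R^n$.
\end{definition}
Taking $\dim S=1$ shows that such a form has no zero in $\Z^n\setminus\{0\}$. Its restrictions are again of finite type.

\subsection{Main Results}
Let $n\ge2$.

\begin{main}[Finite Type]\label{main1}
\
\begin{itemize}
\item[(A)] There is $C=C(n,d)$ such that every decomposable form of finite type, of degree $d$ in $n$ variables, satisfies
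\[
\big|N_F(m)-V(F)m^{n/d}\big|\le C\,m^{(n-1)/d}\qquad\text{for all }m\ge1 .
\]
\item[(B)] Suppose that such forms exist. Then there is $c=c(n,d)>0$ such that, for every $m\ge1$, one of them satisfies
\[
N_F(m)-V(F)m^{n/d}\ge c\,m^{(n-1)/d}.
\]
\end{itemize}
\end{main}

\begin{corollary}[Short Intervals, Powers]\label{cor}
Let $F$ be of finite type.
\begin{itemize}
\item[(A)] $N_F(m+m^{1-1/d})-N_F(m)\lesssim m^{(n-1)/d}$ for all $m\ge1$.
\item[(B)] The function
\[
\sum_{x\in\Z^n\setminus\{0\}}|F(x)|^{-z}-\frac{V(F)\,z}{z-n/d},\qquad \operatorname{Re}z>\frac nd,
\]
extends holomorphically to $\operatorname{Re}z>(n-1)/d$. In this half-plane it is $O\big(|z|/(\operatorname{Re}z-(n-1)/d)\big)$.
\end{itemize}
\end{corollary}

For $Z\subset\R^n$, let $N_{F,Z}(m)=\#\{x\in\Z^n\setminus Z:|F(x)|\le m\}$.

\begin{main}[Finite Volume]\label{main2}
There are $C,\delta>0$, depending only on $n$ and $d$, such that the following holds for every decomposable form $F$ of degree $d$ in $n$ variables.
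\begin{itemize}
\item[(A)] Suppose that $V(F)<\infty$. Then there is a union $Z$ of at most $C$ proper rational subspaces such that, for all $m\ge1$,
\begin{equation}\label{m2a}
\big|N_{F,Z}(m)-V(F)m^{n/d}\big|\le C\,V(F)^{\delta}m^{(n-\delta)/d}.
\end{equation}
Moreover, $V(F)\le C$. If $F$ has no zero in $\Z^n\setminus\{0\}$, then also
\begin{equation}\label{m2b}
\big|N_{F,Z}(m)-V(F)m^{n/d}\big|\le C\,m^{(n-1)/d}(\log2m)^{n-1}.
\end{equation}
\item[(B)] Suppose that $V(F)=\infty$. Then $N_{F,Z}(m)/m^{n/d}\to\infty$ as $m\to\infty$, for every finite union $Z$ of proper subspaces.
\end{itemize}
\end{main}

\begin{remark}
The optimality in Main Theorem \ref{main1} concerns bounds that are uniform in $F$. A single form, such as $x_1^2+x_2^2$, can have a smaller error. We do not claim that $\delta$ or the power of the logarithm in Main Theorem \ref{main2} is optimal. The proof bounds the number of subspaces in $Z$, but does not locate them.
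\end{remark}

\begin{exam}
Let $\mathbb K$ be a number field of degree $d>n$ whose only proper subfield is $\Q$. Let $\omega_1,\dots,\omega_n$ be integers of $\mathbb K$ that are linearly independent over $\Q$. By \cite{S1,T1}, the norm form $N_{\mathbb K/\Q}(\sum\omega_\nu x_\nu)$ is of finite type. So it has $V(F)m^{n/d}+O(m^{(n-1)/d})$ solutions, with a constant independent of $\mathbb K$ and of the $\omega_\nu$.
\end{exam}

\begin{exam}\label{exG}
Suppose that $d>n$ and that any $n$ of the $L_i$ are linearly independent. The $n$ largest coordinates of a nonzero $j\in W$ have a positive sum. Hence $V(F)<\infty$ by Lemma \ref{bal} below. This applies to the form $G$ in (\ref{G}), which has no nonzero integer zero. Although $N_G(1)=\infty$, (\ref{m2b}) gives
\[
N_{G,Z}(m)=V(G)m^{3/4}+O\big(m^{1/2}(\log2m)^2\big).
\]
\end{exam}

\section{Polyhedra and Balancing Conditions}\label{sec4}
In Sections \ref{sec4}, \ref{sec5} and \ref{sec7} we allow $n=1$, which is needed for an induction.

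\begin{lemma}\label{bal}
We have $V(F)<\infty$ if and only if ${\bf N}(P_F)$ is balanced along $W$. In that case ${\bf N}(F)$ is balanced along ${\bf 1}^\perp\subset\R^n$, and there is $c_0=c_0(n,d)>0$ such that
\begin{align}
\max_{\alpha\in\Lambda(F)}\langle\alpha,u\rangle&\ge c_0|u|\qquad\text{for all }u\in{\bf 1}^\perp,\label{b1}\\
\max_{I:\,\det L_I\ne0}j(I)&\ge c_0|j|\qquad\text{for all }j\in W.\label{b2}
\end{align}
\end{lemma}

\begin{proof}
Let $V(F)<\infty$, so that $P_F\ne0$. By dominated convergence, subsets $B_t$ of $\{|F|\le1\}$ whose indicator functions tend to $0$ almost everywhere as $t\to\infty$ must have $\vol(B_t)\to0$.

Suppose that $0\ne u\in{\bf 1}^\perp$ and $\langle\alpha,u\rangle\le0$ for all $\alpha\in\Lambda(F)$. For a small $\eta>0$ and all $t\ge0$, the boxes $B_t=\{|x_\nu|\le\eta2^{tu_\nu}\text{ for all }\nu\}$ lie in $\{|F|\le1\}$ and have equal volumes. Since some $u_\nu$ is negative, their indicator functions tend to $0$ almost everywhere. This is a contradiction.

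Next, suppose that $0\ne j\in W$ and $j(I)\le0$ whenever $\det L_I\ne0$. The ellipsoids $B_t=\{\|x\|_{tj}\le1\}$ lie in $\{|F|\le1\}$ by (\ref{amgm}). Their volumes are bounded below, because $\Delta(tj)\le\Delta(0)$ by (\ref{CB}). Some $j_i$ is positive, and $|L_i|\le2^{-tj_i}$ on $B_t$. This is again a contradiction. So both polyhedra are balanced.

For a balanced polyhedron, compactness of the unit sphere gives (\ref{b1}) or (\ref{b2}) with some positive constant. That constant depends only on the set of exponents and on the involution. For given $n$ and $d$ there are finitely many of these, so one $c_0$ works for all.

Conversely, let ${\bf N}(P_F)$ be balanced along $W$, so that (\ref{b2}) holds. The space $W$ is covered by the dual faces
\[
\{j\in W:\ j(I)\ge j(I')\ \text{whenever}\ \det L_{I'}\ne0\},\qquad\det L_I\ne0 .
\]
On the dual face of $I$, the corresponding monomial in (\ref{CB}) gives
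\begin{equation}\label{mono}
\Delta(j)\ge|\det L_I|\,2^{j(I)}\ge|\det L_I|\,2^{c_0|j|}.
\end{equation}
By (\ref{part})--(\ref{geom}), we obtain $V(F)\lesssim\sum_{j\in\Gamma}\Delta(j)^{-1}<\infty$.
\end{proof}

\section{Arithmetic Lemmas}\label{sec5}
The bound (\ref{mono}) still involves the coefficients of $F$. We remove them by using the integrality of $F$.

\subsection{Reduced Bases and Heights}
We recall three standard facts.

\begin{itemize}
\item[(R)] For a Euclidean norm on $\R^n$, let $\lambda_\nu$ be the successive minima of $\Z^n$ and let $\Delta$ be its covolume. Then $\lambda_1\cdots\lambda_n\approx\Delta$, and $\Z^n$ has a basis $b_1,\dots,b_n$, called \emph{reduced}, such that
\[
\Big\|\sum_\nu y_\nu b_\nu\Big\|\approx\max_\nu|y_\nu|\lambda_\nu\qquad(y\in\R^n).
\]
Indeed, Minkowski's second theorem and a basis with $\|b_\nu\|\le n\lambda_\nu$ are given in \cite[Chapters V and VIII]{Ca}. The lower bound then follows from Cramer's rule and Hadamard's inequality.
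\item[(L)] Let $R\ge2$. Suppose that $\beta_1,\dots,\beta_k$ lie in a number field $\mathbb K\subset\C$ and have heights at most $\log R$. Let $\beta$ be the value at these numbers of an integer polynomial with coefficients bounded by $R$. Then $h(\beta)\le C\log R$, and either $\beta=0$ or $R^{-C}\le|\beta|\le R^C$. Here $C$ depends only on $k$, $[\mathbb K:\Q]$ and the degree of the polynomial. This is Liouville's inequality \cite[Section 1.5]{BG}.
\item[(G)] The projective heights of the factors satisfy $\sum_ih(L_i)\le h(F)+O(1)$. This is Gelfond's inequality \cite[Section 1.6]{BG}.
\end{itemize}

\subsection{Centering}
Replacing each $L_i$ by $2^{j_i^0}L_i$, where $j^0\in W$, leaves $F$ unchanged and translates the family of norms $\|\cdot\|_j$. A change of basis of $\Z^n$ does not affect $N_F$, $V(F)$, $\lambda_\nu(j)$ or $\Delta(j)$.

\begin{proposition}[Centering]\label{cen}
Let $V(F)<\infty$. After these two operations, there is $M\ge2$ with the following properties, where
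\[
Q(j)=M\,2^{|j|}
\]
and $c_1,C_1>0$ depend only on $n$ and $d$.
\begin{itemize}
\item[(1)] $L_i=\gamma_iL_i^*$ with $M^{-C}\le|\gamma_i|\le M^C$. The coefficients of all the $L_i^*$ lie in a Galois number field of degree at most $d!$, and have heights at most $C\log M$.
\item[(2)] $Q(j)^{-C_1}\le\lambda_1(j)\le\lambda_n(j)\le Q(j)^{C_1}$ for all $j\in W$.
\item[(3)] $\Delta(j)\gtrsim Q(j)^{c_1}$ for all $j\in W$.
\item[(4)] $V(F)\gtrsim1/M$.
\end{itemize}
\end{proposition}

\begin{proof}
By (\ref{mono}), $\Delta$ attains a minimum on $W$. Translate this minimum to $j=0$, and put $M=\max\{2,\Delta(0)\}$. Take a reduced basis for $\|\cdot\|_0$ as the standard basis. Property (4) holds because the ellipsoid $\{\|x\|_0\le1\}$ lies in $\{|F|\le1\}$.

Write $\lambda_\nu(0)=2^{s-u_\nu}$ with $u\in{\bf 1}^\perp$, so that $2^{ns}\approx\Delta(0)$. The coefficient of $x_\nu$ in $L_i$ is $O(\lambda_\nu(0))$. Hence each nonzero coefficient $f_\alpha$ of $F$, being an integer, satisfies
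\[
1\le|f_\alpha|\lesssim\prod_\nu\lambda_\nu(0)^{\alpha_\nu}=2^{ds-\langle\alpha,u\rangle}.
\]
Now (\ref{b1}) gives $c_0|u|\le ds+O(1)$. It follows that $\Delta(0)\gtrsim1$, so $\Delta(0)\approx M$, and that $|s|+|u|\lesssim\log M$. Thus $M^{-C}\le\lambda_\nu(0)\le M^C$. Since $2^{-|j|}\|x\|_0\le\|x\|_j\le2^{|j|}\|x\|_0$, we obtain (2).

Let $\gamma_i$ be a coefficient of $L_i$ of largest modulus, and put $L_i^*=L_i/\gamma_i$. Then $|\gamma_i|\le M^C$ and $1\le\max|f_\alpha|\lesssim\prod_i|\gamma_i|$. This gives the two-sided bound for $\gamma_i$, and also $h(F)\lesssim\log M$. By unique factorization, every automorphism of $\C$ permutes the lines $\C L_i$. So the ratios of the coefficients of the individual $L_i$ together generate a Galois number field of degree at most $d!$. One coefficient of $L_i^*$ equals $1$, so each of its coefficients has height at most $h(L_i)$. Now (G) completes the proof of (1).

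By (1) and (L), every nonzero $\det L_I$ has modulus at least $M^{-C}$. So (\ref{mono}) and the minimality of $\Delta(0)$ give
\[
\Delta(j)\ge M^{-C}2^{c_0|j|}\qquad\text{and}\qquad\Delta(j)\gtrsim M.
\]
Take the geometric mean of these bounds with weights $\theta=1/(2C+2)$ and $1-\theta$. The result is $\Delta(j)\gtrsim M^{1/2}2^{c_0\theta|j|}$, which implies (3).
\end{proof}

We call $F$ \emph{centered} when these normalizations have been made.

\subsection{Exceptional Subspaces}
Outside a few subspaces, no lattice vector is much shorter than the last minimum.

\begin{theorem}\label{exc}
Let $F$ be centered and let $0<\epsilon<1$. There is a union $Z$ of at most $C(n,d,\epsilon)$ proper rational subspaces, containing all integer zeros of $F$, such that
\begin{equation}\label{exc1}
\|x\|_j\ge c(n,d,\epsilon)\,Q(j)^{-\epsilon}\lambda_n(j)\qquad\text{for all }j\in W,\ x\in\Z^n\setminus Z .
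\end{equation}
\end{theorem}

The proof is in Section \ref{sec9}. We may assume $c_1\le1$. Until the end of Section \ref{sec8}, we fix $\epsilon=c_1/(4n)$ and the corresponding set $Z$. Since $\lambda_n(j)\gtrsim\Delta(j)^{1/n}\gtrsim Q(j)^{4\epsilon}$, we have
\begin{equation}\label{exc2}
\|x\|_j\gtrsim Q(j)^{\epsilon}\qquad\text{for all }j\in W,\ x\in\Z^n\setminus Z .
\end{equation}

\section{Estimate of One Dyadic Piece}\label{sec6}
We use Davenport's principle in the following form. Single points count as intervals.

\begin{lemma}\label{dav}
Let $E$ be a Borel subset of the box $B=\prod_\nu[-R_\nu,R_\nu]$. Suppose that every line meets $E$ in a union of at most $\kappa$ intervals. Put $\Pi=\max_\nu\prod_{\mu\ne\nu}(2R_\mu+1)$. Then
\[
|\#(E\cap\Z^n)-\vol(E)|\le n\kappa\Pi .
\]
Also, a proper subspace contains at most $\Pi$ points of $B\cap\Z^n$.
\end{lemma}

\begin{proof}
The length of an interval and the number of integers in it differ by at most $1$. Replace counting measure by Lebesgue measure in one coordinate at a time. By Fubini's theorem, each replacement changes the measure of $E$ by at most $\kappa\Pi$. For the last assertion, on a proper subspace some coordinate is determined by the others.
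\end{proof}

For a centered form and $j\in\Gamma$, put
\[
\mathcal E_j=\#(D_j\cap\Z^n)-\vol(D_j),\qquad
\mathcal E_j^Z=\#\big((D_j\cap\Z^n)\setminus Z\big)-\vol(D_j).
\]

\begin{lemma}[Discrepancy Estimates]\label{one}
For all $j\in\Gamma$,
\begin{align}
|\mathcal E_j|&\lesssim\big(H/\lambda_1(j)\big)^{n-1},\label{e1}\\
|\mathcal E_j^Z|&\lesssim\big(1+H/\lambda_1(j)\big)^{n-1},\label{e2}\\
|\mathcal E_j^Z|&\lesssim Q(j)^{n\epsilon}\,\frac{H^n}{\Delta(j)}\,\min\Big\{1,\frac{\lambda_n(j)}{H}\Big\}.\label{e3}
\end{align}
\end{lemma}

\begin{proof}
We omit $j$ from $\lambda_\nu$, $\Delta$ and $Q$, and use coordinates with respect to a reduced basis for $\|\cdot\|_j$. By (\ref{ell}) and (R), $D_j$ lies in a box with $R_\nu=CH/\lambda_\nu$. It is defined by $O(1)$ polynomial inequalities of degree at most $2d$, so every line meets it in $O(1)$ intervals. Lemma \ref{dav} gives
\begin{equation}\label{e0}
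|\mathcal E_j|+|\mathcal E_j^Z|\lesssim\prod_{\nu=1}^{n-1}\Big(1+\frac H{\lambda_\nu}\Big).
\end{equation}
This implies (\ref{e2}). It also implies (\ref{e1}) when $\lambda_1\le2\sqrt d\,H$. If $\lambda_1>2\sqrt d\,H$, then $D_j$ contains no lattice point, and
\[
|\mathcal E_j|=\vol(D_j)\lesssim(H/\lambda_1)^n\le(H/\lambda_1)^{n-1}.
\]

We turn to (\ref{e3}). If $\lambda_n\le H$, then the right side of (\ref{e0}) is $\approx H^{n-1}\lambda_n/\Delta$, which suffices. Let $\lambda_n>H$. The volume of $D_j$ is $O(H^n/\Delta)$. If $D_j$ contains a lattice point outside $Z$, then (\ref{exc1}) gives $\lambda_n\lesssim Q^\epsilon H$. The number of lattice points in the box is then
\[
\lesssim\prod_{\nu=1}^n\Big(1+\frac H{\lambda_\nu}\Big)\lesssim\prod_{\nu=1}^n\frac{Q^\epsilon H}{\lambda_\nu}\approx Q^{n\epsilon}\frac{H^n}{\Delta}.\qedhere
\]
\end{proof}

\section{Summation Over the Dyadic Pieces}\label{sec7}

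\subsection{Sum of the First Minima}
For a form of finite type, the first minimum grows exponentially away from boundedly many points of $W$.

\begin{proposition}\label{centers}
Let $F$ be of finite type, with $n\ge1$. There is a nonempty set $J\subset W$ with $\#J\lesssim1$ such that
\begin{equation}\label{cent}
\lambda_1(j)\gtrsim\min_{j'\in J}2^{c|j-j'|}\qquad\text{for all }j\in W .
\end{equation}
Consequently, $\sum_{j\in\Gamma}\lambda_1(j)^{-\rho}\le C(n,d,\rho)$ for every $\rho>0$.
\end{proposition}

\begin{proof}
We argue by induction on $n$. The assertion (\ref{cent}) is invariant under translations of $W$ and changes of basis, so we may assume that $F$ is centered. If $n=1$, then $\lambda_1(j)=\Delta(j)$, and Proposition \ref{cen}(3) allows $J=\{0\}$.

Let $n\ge2$, and let $S$ be one of the nonzero subspaces that make up $Z$. The form $F|_S$ is of finite type in fewer variables. Its factorization $\pm\prod_i(L_i|_S)$ has the same involution, and so the same space $W$. Its norms are the restrictions of the norms $\|\cdot\|_j$ to $S$. The induction hypothesis provides $J_S\subset W$ with $\#J_S\lesssim1$ and
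\[
\|x\|_j\gtrsim\min_{j'\in J_S}2^{c|j-j'|}\qquad\text{for all }j\in W,\ 0\ne x\in S\cap\Z^n .
\]
For $x\in\Z^n\setminus Z$, (\ref{exc2}) gives $\|x\|_j\gtrsim2^{\epsilon|j|}$. So (\ref{cent}) holds with $J=\{0\}\cup\bigcup_SJ_S$. The last assertion follows from (\ref{geom}).
\end{proof}

\subsection{Number of Nonempty Pieces}
The next lemma is needed only for the power of the logarithm in (\ref{m2b}).

\begin{lemma}\label{nonempty}
Let $V(F)<\infty$ and $R\ge1$. There are $O(R^{n-1})$ indices $j\in\Gamma$ with $|j|\le R$ and $D_j\ne\emptyset$.
\end{lemma}

\begin{proof}
Take $x\in D_j$. Among the sets $I$ with $\det L_I\ne0$, choose one that minimizes $\prod_{i\in I}|L_i(x)|/|\det L_I|$. For $k\notin I$, write $L_k=\sum_{i\in I}\beta_{ki}L_i$. Cramer's rule and minimality give $|\beta_{ki}L_i(x)|\le|L_k(x)|$ for every $i\in I$. Hence $|L_k(x)|\approx\max_{i\in I}|\beta_{ki}L_i(x)|$, which means that
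\[
2^{-j_k}\approx\max_{i\in I}|\beta_{ki}|\,2^{-j_i}.
\]
The $\beta_{ki}$ depend only on $I$. So $I$ and the differences $j_i-j_{i'}$ with $i,i'\in I$ determine $j\in W$ up to $O(1)$. These differences are integers of size at most $2R$, and they are determined by $n-1$ of them.
\end{proof}

\section{Proof of Main Theorems \ref{main1}--\ref{main2}}\label{sec8}

\subsection{Forms of Finite Type}

\begin{proof}[Proof of (A) of Main Theorem \ref{main1}]
Center $F$. Its only integer zero is the origin. By (\ref{part}), (\ref{e1}) and Proposition \ref{centers} with $\rho=n-1$,
\[
\big|N_F(m)-1-V(F)H^n\big|\le\sum_{j\in\Gamma}|\mathcal E_j|\lesssim H^{n-1}\sum_{j\in\Gamma}\lambda_1(j)^{-(n-1)}\lesssim H^{n-1}.
\]
Since $H\ge1$, the contribution of the origin is absorbed.
\end{proof}

\begin{proof}[Proof of (B) of Main Theorem \ref{main1}]
Fix one form $F_1$ of finite type for the given $n$ and $d$. Let $A$ be the sum of the absolute values of its coefficients. For a positive integer $p$, put $F_p(x)=F_1(x_1,\dots,x_{n-1},px_n)$. This substitution permutes the rational subspaces, so $F_p$ is of finite type. Also $V(F_p)=V(F_1)/p$. The solutions with $x_n=0$ give
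\[
N_{F_p}(m)\ge\big(2\lfloor(m/A)^{1/d}\rfloor+1\big)^{n-1}\ge(m/A)^{(n-1)/d}.
\]
For a given $m$, choose $p$ so large that $V(F_p)m^{n/d}$ is less than half of the right side.
\end{proof}

\subsection{Forms of Finite Volume}

\begin{proof}[Proof of (A) of Main Theorem \ref{main2}]
Center $F$. By Proposition \ref{cen}(3) and (\ref{geom}), we have $V(F)\lesssim\sum_jQ(j)^{-c_1}\lesssim1$. Since $Z$ contains the integer zeros of $F$, the left sides of (\ref{m2a}) and (\ref{m2b}) are at most $\sum_{j\in\Gamma}|\mathcal E_j^Z|$.

Put $\theta=\min\{1,c_1/(4C_1)\}$. By Proposition \ref{cen}(2),
\[
\min\{1,\lambda_n(j)/H\}\le(\lambda_n(j)/H)^\theta\le Q(j)^{c_1/4}H^{-\theta}.
\]
Recall that $n\epsilon=c_1/4$. Then (\ref{e3}) and Proposition \ref{cen}(3) give $|\mathcal E_j^Z|\lesssim H^{n-\theta}Q(j)^{-c_1/2}$. Summing by (\ref{geom}) and using Proposition \ref{cen}(4), we find
\[
\sum_{j\in\Gamma}|\mathcal E_j^Z|\lesssim H^{n-\theta}M^{-c_1/2}\lesssim H^{n-\theta}V(F)^{c_1/2}.
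\]
This proves (\ref{m2a}) with $\delta=\min\{\theta,c_1/2\}$.

Now suppose that $F$ has no zero in $\Z^n\setminus\{0\}$. Then $\lambda_1(j)\ge1$ by (\ref{amgm}). By (\ref{ell}) and (\ref{exc2}), there is $A=A(n,d)\ge2n/c_1$ such that $D_j\cap\Z^n\subset Z$ whenever $Q(j)>(2H)^A$. These indices contribute only their volumes, whose sum is
\[
\lesssim H^n\sum_{Q(j)>(2H)^A}Q(j)^{-c_1}\le H^n(2H)^{-Ac_1/2}\sum_{j\in\Gamma}Q(j)^{-c_1/2}\lesssim1 .
\]
The other indices satisfy $|j|\le A\log_2(2H)$. By Lemma \ref{nonempty}, only $O((\log2H)^{n-1})$ of them have $D_j\ne\emptyset$. Each of these contributes $O(H^{n-1})$ by (\ref{e2}). This proves (\ref{m2b}).
\end{proof}

\begin{proof}[Proof of (B) of Main Theorem \ref{main2}]
Let $E_R=\{x:|x|\le R,\ |F(x)|\le1\}$. Lemma \ref{dav}, applied to the dilate $HE_R$, gives $\liminf_{m\to\infty}N_{F,Z}(m)/H^n\ge\vol(E_R)$. Let $R\to\infty$.
\end{proof}

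\subsection{Proof of Corollary \ref{cor}}
Part (A) follows from Main Theorem \ref{main1}, the bound $V(F)\lesssim1$ and the mean value theorem. For (B), partial summation shows that the function in question equals
\[
z\int_1^\infty\big(N_F(m)-1-V(F)m^{n/d}\big)m^{-z-1}\,dm .
\]
By Main Theorem \ref{main1}, the integral converges absolutely for $\operatorname{Re}z>(n-1)/d$ and satisfies the stated bound. \qed

\section{Exceptional Subspaces}\label{sec9}
It remains to prove Theorem \ref{exc}. We use the following consequence of the main theorem of \cite{S3}, in which the constants are explicit.

\begin{theorem}[Schmidt's Quantitative Subspace Theorem]\label{sst}
Given $k\ge2$, $D\ge1$ and $0<\eta<1$, there is $B=B(k,D,\eta)$ with the following property. Let $\ell_1,\dots,\ell_k$ be linearly independent linear forms in $k$ variables. Suppose that their coefficients lie in a real number field of degree at most $D$ and have heights at most $\log R$, where $R\ge2$. Then the solutions $y\in\Z^k$ of
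\[
|\ell_1(y)\cdots\ell_k(y)|<|\det(\ell_1,\dots,\ell_k)|\,|y|^{-\eta},\qquad|y|\ge R^B,
\]
lie in at most $B$ proper rational subspaces.
\end{theorem}

\subsection{Isolated Vectors}
Let $\ell_1,\dots,\ell_p$ be linear forms of rank $N$ on $\R^N$. Suppose that their coefficients lie in a real number field of degree at most $D$ and have heights at most $\log M_0$, where $M_0\ge2$. For $a\in\R^p$, put $|w|_a=\max_i2^{a_i}|\ell_i(w)|$. Fix $0<\sigma<1$.

\begin{definition}
A primitive vector $w\in\Z^N$ is {\bf isolated at level} $T\ge M_0$ if there is $a\in\R^p$ with $2^{|a|}\le T$ such that
\[
|w'|_a\ge T^\sigma|w|_a\qquad\text{for all }w'\in\Z^N\setminus\Z w .
\]
We call $w$ isolated if it is isolated at some level.
\end{definition}

\begin{lemma}\label{iso}
The number of isolated vectors is bounded in terms of $N,p,D$ and $\sigma$.
\end{lemma}

\begin{proof}
In this proof, constants depend on $N,p,D,\sigma$. For each isolated $w$, fix one level $T(w)$ and one corresponding weight $a(w)$.

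\smallskip\noindent
{\bf Step 1. Size.} By (L) and Cramer's rule, $M_0^{-C}|v|\le\max_i|\ell_i(v)|\le M_0^C|v|$ for all $v\in\R^N$. An isolated $w$ minimizes $|\cdot|_{a(w)}$ on $\Z^N\setminus\{0\}$. Comparison with a standard basis vector gives
\begin{equation}\label{size}
|w|\le T(w)^{C}.
\end{equation}

\noindent
{\bf Step 2. A bounded range of levels.} Let $R\ge2$ and $A\ge1$. We claim that $O_A(1)$ isolated vectors have $R\le T(w)\le R^A$. Cover the cube $|a|\le A\log_2R$ by $O_A(1)$ sets of diameter at most $(\sigma/3)\log_2R$. Suppose that two such vectors $w$ and $w'\ne\pm w$ have their weights $a$ and $a'$ in the same set. Then
\[
|w'|_a\ge R^\sigma|w|_a\ge R^{2\sigma/3}|w|_{a'}\ge R^{5\sigma/3}|w'|_{a'}\ge R^{4\sigma/3}|w'|_a,
\]
which is impossible. The claim follows.

\smallskip\noindent
{\bf Step 3. Descent.} Let $U$ be any rational subspace of dimension $k\ge2$. We show that the isolated vectors in $U$ lie in $O(1)$ proper rational subspaces of $U$. Iterating this from $U=\R^N$ down to lines proves the lemma.

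We may assume that the isolated vectors in $U$ span $U$. By (\ref{size}), there is a least $R\ge M_0$ such that those with $T(w)\le R$ span $U$. Those with $T(w)<R$ then lie in one proper subspace. Let $A$ be a large constant, to be chosen below. By Step 2, those with $R\le T(w)\le R^A$ lie in $O_A(1)$ lines. It remains to treat the vectors $w\in U$ with $T:=T(w)>R^A$. The constants $C$ and $C_2$ below do not depend on $A$.

By (\ref{size}), $U$ contains $k$ independent integer vectors of size at most $R^C$. So $U\cap\Z^N$ has a basis of size at most $R^C$ \cite[Chapter V]{Ca}. In this basis, the coefficients of the forms $\ell_i|_U$ have heights at most $C\log R$. By Cramer's rule and (\ref{size}), the coordinate vector $y\in\Z^k$ of $w$ satisfies $|y|\le T^{C_2}$, where $C_2\ge1$.

Put $a=a(w)$. Choose a set $I$ of $k$ indices that maximizes $2^{a(I)}|\det\ell_I|$, where $\det\ell_I$ is the determinant of $(\ell_i|_U)_{i\in I}$ in this basis. By Cramer's rule, $|v|_a\le k\max_{i\in I}2^{a_i}|\ell_i(v)|$ for $v\in U$. Minkowski's second theorem therefore bounds the product of the successive minima of $U\cap\Z^N$ for $|\cdot|_a$ by $k^k2^{a(I)}|\det\ell_I|$. The first minimum is $|w|_a$, and the second is at least $T^\sigma|w|_a$. For large $A$, it follows that
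\begin{equation}\label{prod}
\prod_{i\in I}|\ell_i(w)|\le2^{-a(I)}|w|_a^k\le k^kT^{-\sigma}|\det\ell_I|<T^{-\sigma/2}|\det\ell_I| .
\end{equation}

If the left side vanishes, then $w$ lies in the span of the integer points of $U\cap\ker\ell_i$ for some $i\in I$. There are at most $p$ such spans, and they are proper subspaces of $U$. If it does not vanish, then (L) and (\ref{prod}) give
\[
(R|y|)^{-C}\le R^{C-A\sigma/2},\qquad\text{that is,}\qquad|y|\ge R^{A\sigma/(2C)-2}.
\]
Moreover, the right side of (\ref{prod}) is at most $|\det\ell_I|\,|y|^{-\eta}$ with $\eta=\sigma/(2C_2)$. Choose $A$ so large that $y$ satisfies the size condition of Theorem \ref{sst} for this $\eta$ and the height bound $C\log R$. Applying that theorem to each of the $O(1)$ sets $I$ completes Step 3.
\end{proof}

\subsection{Proof of Theorem \ref{exc}}
In this proof, implied constants may depend on $\epsilon$. For each $j\in W$, fix a reduced basis $b_1,\dots,b_n$ for $\|\cdot\|_j$, and let $S_k(j)$ be the span of $b_1,\dots,b_k$. Let $Q_0=Q_0(n,d,\epsilon)$ be large. For $1\le k<n$, call $(j,k)$ a \emph{gap} if
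\[
Q(j)\ge Q_0\qquad\text{and}\qquad\lambda_{k+1}(j)\ge Q(j)^{\epsilon/n}\lambda_k(j).
\]

We claim that the gaps produce only $O(1)$ distinct subspaces $S_k(j)$. Fix $k$, and let $(j,k)$ be a gap. The vector $w=b_1\wedge\dots\wedge b_k$ is primitive in $\bigwedge^k\Z^n$ and determines $S_k(j)$. By (R), the linear map that sends the vectors $b_\nu/\lambda_\nu(j)$ to an orthonormal basis has bounded norm and bounded inverse. The same holds for its $k$th exterior power. So, with $b_K=\bigwedge_{\nu\in K}b_\nu$,
\[
\Big\|\sum_{\#K=k}y_Kb_K\Big\|_j\approx\max_K|y_K|\prod_{\nu\in K}\lambda_\nu(j).
\]
An integer vector $w'\notin\Z w$ has $y_K\ne0$ for some $K\ne[k]$. Hence
\begin{equation}\label{gap}
\|w'\|_j\gtrsim\frac{\lambda_{k+1}(j)}{\lambda_k(j)}\|w\|_j\ge Q(j)^{\epsilon/n}\|w\|_j .
\end{equation}

Consider the real linear forms $\operatorname{Re}L_I^*$ and $\operatorname{Im}L_I^*$ on $\bigwedge^k\R^n$, where $\#I=k$. They have full rank and do not depend on $j$. Give both of them the weight $j(I)+\sum_{i\in I}\log_2|\gamma_i|$, and call the resulting weight vector $a$. By (\ref{CB}), we have $|\cdot|_a\approx\|\cdot\|_j$. By Proposition \ref{cen}(1) and (L), the coefficients of these forms lie in a real number field of degree at most $2\,d!$. In addition, for some $C_3=C_3(n,d)\ge1$, their heights are at most $C_3\log M$, and $2^{|a|}\le Q(j)^{C_3}$.

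If $Q_0$ is large enough, (\ref{gap}) now shows that $w$ is isolated at level $Q(j)^{C_3}$, with $M_0=M^{C_3}$ and $\sigma=\epsilon/(2nC_3)$. Lemma \ref{iso} proves the claim.

Let $Z$ be the union of these $O(1)$ subspaces $S_k(j)$ and of the spans of the sets $\Z^n\cap\ker L_i$, $i\in[d]$. All of them are proper and rational, and $Z$ contains the integer zeros of $F$. Let $x\in\Z^n\setminus Z$ and $j\in W$.

\smallskip\noindent
{\bf Case 1.} Let $Q(j)<Q_0$. Then Proposition \ref{cen}(2) gives $\|x\|_j\ge\lambda_1(j)\ge Q_0^{-2C_1}\lambda_n(j)$.

\smallskip\noindent
{\bf Case 2.} Let $Q(j)\ge Q_0$. Write $x=\sum y_\nu b_\nu$, and let $k_0$ be the largest index with $y_{k_0}\ne0$. Then $x\in S_k(j)$ for all $k\ge k_0$. Since $x\notin Z$, no pair $(j,k)$ with $k_0\le k<n$ is a gap. Therefore
\[
\|x\|_j\gtrsim\lambda_{k_0}(j)\ge Q(j)^{-\epsilon}\lambda_n(j).
\]
In both cases (\ref{exc1}) holds. \qed

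\end{document}
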